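\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,cite}
\usepackage[left=3cm,right=3cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^{N-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\title[Rectifiability of the critical set for $p$-Laplace equations]{Rectifiability of the critical set for solutions\\ of $p$-Laplace equations with positive source}
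\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $p>1$ and in every dimension $N\ge 2$, the critical set of a solution of $-\Delta_p u=f$ is $(N-1)$-rectifiable and has locally finite $(N-1)$-dimensional measure, provided that $f$ is positive and square-Dini continuous. The condition on the modulus of continuity is optimal. For a positive source which is only continuous, the critical set has dimension at most $N-1$. We derive endpoint summability results for $1/|\nabla u|$ and $D^2u$, and an exact formula for the measure of the critical set of the $p$-torsion function.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Overview}
Let $p>1$, let $\Omega\subseteq\R^N$ be open, $N\ge 2$, and let $u\in W^{1,p}_\loc(\Omega)$ be a weak solution of
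\begin{equation}\label{equation}
-\Delta_p u=f\quad\text{in }\Omega,\qquad f\in C^0(\Omega),\quad f>0.
\end{equation}
It is well known that $u\in C^{1,\alpha}_\loc(\Omega)$. This paper is about the size and the structure of the critical set
\[
Z=\{x\in\Omega:\nabla u(x)=0\}.
\]
For $p\ne2$ this is the set where the equation degenerates. Second order regularity, strong comparison principles and constant rank theorems are classical in $\Omega\setminus Z$, and the difficulty in using them lies in what happens at $Z$.

A typical example is the theorem of Borrelli, Mosconi and Squassina \cite{BMS} on the uniqueness of the maximum point of quasi-concave solutions in convex planar domains. Its proof starts from the fact that $Z$ is Lebesgue negligible, so that the convex set of maximum points is at most a segment, and then rules out segments by a reflection argument. Without convexity the critical set can be much larger than a point. For instance, the $p$-torsion function of an annulus is critical on a whole sphere. One is thus led to ask whether a hypersurface is the worst that can occur.

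If $p=2$ and $f$ is H\"older or Dini continuous, the answer is elementary. In that case $u\in C^2$ and $\Delta u\ne0$, so near each point some $\partial_{ii}u$ does not vanish and $Z$ is contained in the $C^1$ hypersurface $\{\partial_iu=0\}$. This argument has no counterpart for $p\neq 2$. Already for the radial solution $-|x|^{p/(p-1)}$, the Hessian at the critical point vanishes if $p<2$ and does not exist if $p>2$. To our knowledge, the available results are the following.
\begin{enumerate}
\item Lou \cite{Lou} proved that $|Z|=0$. This also follows from the $W^{1,2}_\loc$ regularity of $|\nabla u|^{p-2}\nabla u$, see \cite{CM,ACF}.
\item For the Dirichlet problem with a positive and locally Lipschitz reaction $f(u)$, Damascelli and Sciunzi \cite{DS1} proved that $|\nabla u|^{-(p-1)s}$ is summable for all $s<1$. This estimate is the basis of their Harnack inequalities and comparison principles \cite{DS2}. For the Laplacian with a Sobolev source, bounds with a logarithmic loss appear in \cite{BCM}.
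\item For $p>2$, Lee and Oh \cite{LO} recently proved the $C^{p'}$ regularity conjecture, which gives $|\nabla u|^{p-1}\le C\dist(\cdot,Z)$. Together with (2), this implies that $Z$ has dimension at most $N-1$ when $p>2$ and the reaction is Lipschitz.
\end{enumerate}
These results do not tell whether $\Hm(Z)$ is locally finite, nor whether $Z$ has tangent planes. Finiteness of the measure is known for the free boundary in the obstacle problem, see \cite{BK,Caf} for $p=2$ and \cite{LS} for $p>2$. There, however, the solution has a sign, and the set under study lies on its minimum level, from which the solution grows at a known rate. In our problem $Z$ may meet infinitely many levels and contain saddle points, and for $p<2$ no growth bound like the one in (3) is available. Moreover, no monotonicity formula is at our disposal, and even the homogeneous solutions are far from being classified when $N\ge3$, see \cite{Enache}.

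\subsection{Main results}
By a \emph{modulus} we mean a continuous, concave and non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. A function $f$ has modulus $\omega$ on a set if $|f(x)-f(y)|\le\omega(|x-y|)$ there. We call $f$ \emph{locally square-Dini} if on each compact subset of $\Omega$ it has a modulus satisfying
\begin{equation}\label{dini}
\int_0^1\frac{\omega(s)^2}{s}\,ds<\infty .
\end{equation}
Our results are best stated in terms of the stress field and its length,
\[
V=-|\nabla u|^{p-2}\nabla u,\qquad W=|V|=|\nabla u|^{p-1}.
\]

\begin{theorem}\label{Mth}
Let $p>1$, $N\ge2$, and let $u$ solve \eqref{equation} with $f$ locally square-Dini. Then:
\begin{enumerate}
\item $Z$ is countably $(N-1)$-rectifiable. For every compact $K\subset\Omega$ there is $C$ such that
\[
\big|\{x:\dist(x,Z\cap K)<\eps\}\big|\le C\,\eps\qquad\text{for }0<\eps<1,
\]
and in particular $\Hm(Z\cap K)<\infty$.
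\item For every $\zeta\in C^0_c(\Omega)$,
\begin{equation}\label{limit}
\lim_{\eps\downarrow0}\ \frac1\eps\int_{\{W\le\eps\}}\zeta\,f\,dx=2\int_Z\zeta\,d\Hm .
\end{equation}
\item At $\Hm$-almost every $x\in Z$ the field $V$ is differentiable, with differential $f(x)\,e\otimes e$, where $e$ is a unit normal to the approximate tangent plane of $Z$ at $x$. Hence, as $y\to x$,
\[
u(y)=u(x)-\frac{f(x)^{1/(p-1)}}{p'}\,|(y-x)\cdot e|^{p'}+o(|y-x|^{p'}).
\]
\end{enumerate}
\end{theorem}

The volume bound in (1) is a special case of an estimate which holds for every modulus.

\begin{theorem}\label{Qth}
Let $u$ solve \eqref{equation}, let $K\subset\Omega$ be compact and let $f$ have modulus $\omega$ in a neighbourhood of $K$. Then there is $C$ such that, for $0<\eps<1$,
\begin{equation}\label{quant}
\big|\{x:\dist(x,Z\cap K)<\eps\}\big|+\int_{K\cap\{W\le\eps\}}\big(1+|DV|^2\big)\,dx\le C\,\eps\,\exp\Big(C\int_\eps^1\frac{\omega(s)^2}{s}\,ds\Big).
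\end{equation}
In particular, $Z\cap K$ has upper Minkowski dimension at most $N-1$.
\end{theorem}

Condition \eqref{dini} is exactly what is needed for finiteness of the measure, for each $p$ and $N$.

\begin{theorem}\label{Sth}
Let $p>1$, $N\ge2$, and let $\omega$ be any modulus for which \eqref{dini} fails. Then there are $f:\R^N\to[1/2,2]$ with modulus $\omega$ and a solution of $-\Delta_pu=f$ in $\R^N$ such that $Z\ne\emptyset$ and $\Hm(Z\cap B)=\infty$ for every ball $B$ centred on $Z$.
\end{theorem}

\begin{remark}
A few comments on the scope of these statements are in order.
\begin{itemize}
\item The results are local. They need no boundary condition, no assumption on the domain, and no concavity or stability of the solution.
\item They apply to $-\Delta_pu=g(x,u,\nabla u)$ whenever $u\in C^{1,\alpha}_\loc$ and $g$ is positive and locally square-Dini, for example locally H\"older. Indeed, composition with a H\"older map preserves \eqref{dini}. This includes the equations of \cite{BMS,DS1,DS2}, in all dimensions.
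\item Since \eqref{dini} is weaker than the Dini condition, Theorem \ref{Mth} does not follow from the implicit function theorem even for $p=2$.
\item If $f$ changes sign, the theorems describe $Z$ in the open set $\{f\ne0\}$. We prove nothing at the zeros of $f$. In particular, our results have no bearing on the unique continuation problem for $p$-harmonic functions.
\end{itemize}
\end{remark}

The first consequence extends the summability and regularity results of \cite{DS1} from Lipschitz to continuous sources, and reaches their endpoints under \eqref{dini}.

\begin{corollary}\label{summ}
Let $u$ solve \eqref{equation}.
\begin{enumerate}
\item $|\nabla u|^{-(p-1)s}\in L^1_\loc(\Omega)$ for all $0<s<1$. Moreover, $u\in W^{2,2}_\loc(\Omega)$ if $p<3$, while $u\in W^{2,s}_\loc(\Omega)$ for all $1\le s<\frac{p-1}{p-2}$ if $p\ge3$.
\item If $f$ is locally square-Dini, then $|\nabla u|^{1-p}$ is locally in weak $L^1$, and for $p>3$ the Hessian $D^2u$ is locally in weak $L^{(p-1)/(p-2)}$. If in addition $\Hm(Z)>0$, then $|\nabla u|^{1-p}\notin L^1_\loc(\Omega)$.
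\end{enumerate}
\end{corollary}

The second consequence is an integral formula in which the critical set appears explicitly. Outside $Z$, let $\nu=V/W$ be the outer normal of the super-level sets of $u$, let $\mathrm{II}$ be the second fundamental form of their boundaries, and set
\begin{equation}\label{Qgeo}
Q=W\big(|\mathrm{II}|^2+(p-1)\,|D\nu\,\nu|^2\big).
\end{equation}

\begin{corollary}\label{torsion}
Let $\Omega\subset\R^N$ be a bounded $C^{2,\alpha}$ domain and let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_pu=1$. Then
\[
2\,\Hm(Z)+\int_{\Omega\setminus Z}Q\,dx=\int_{\partial\Omega}\big(1-H\,|\nabla u|^{p-1}\big)\,d\Hm,
\]
where $H$ is the sum of the principal curvatures of $\partial\Omega$, positive for a ball. In particular, if $H\ge0$, then $\Hm(Z)\le\frac12\,\Hm(\partial\Omega)$.
\end{corollary}

\subsection{Sketch of proof}
The equation says that $\Div V=f$, and we use it only through the identity
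\begin{equation}\label{null}
\int\tr(DV\,DX)\,dx=\int f\,\Div X\,dx,
\end{equation}
valid for compactly supported vector fields $X\in W^{1,2}$, and through the classical regularity estimates. Suppose first that $f\equiv1$, and take $X=\zeta\,V/\max\{W,\eps\}$ with a cut-off function $\zeta$. The right hand side vanishes. On the left we find, besides terms with $\nabla\zeta$, two non-negative contributions: the integral of $Q$ over $\{W>\eps\}$, and an integral over $\{W\le\eps\}$ of a quantity comparable to $|DV|^2/\eps$. Since $\Div V=1$, this gives $|\{W\le\eps\}|\le C\eps$ locally. Truncating the gradient in this way goes back to Caffarelli \cite{Caf}, and similar test functions are used in \cite{DS1}. The quantity $Q$ is a weighted form of the integrand of Sternberg and Zumbrun \cite{SZ}. Three further steps are needed.
\begin{enumerate}
\item[{\em a)}] When $f$ is rough it cannot be differentiated. We divide $X$ by a mollification of $f$ whose radius at the point $x$ is $\max\{W(x),\eps\}$. The gradient of this weight has size $\omega(W)/W$, which would lead to the Dini condition. However, it only appears multiplied by the matrix $DV-f\,\nu\otimes\nu$, whose square is controlled by $WQ$. Young's inequality then leaves an error $\omega(W)^2/W$, which is handled by Gronwall's lemma in the variable $\eps$.
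\item[{\em b)}] As $V$ is not known to be Lipschitz, a bound on $\{W\le\eps\}$ is not a bound on a neighbourhood of $Z$. We show that $W$ can grow faster than linearly from a critical point only if $Q$ has a large integral nearby. Thus every ball of radius $\eps$ centred on $Z$ contributes at least $c\,\eps^{N-1}$ to one of the two terms above.
\item[{\em c)}] Being summable, $Q$ has zero $(N-1)$-dimensional density $\Hm$-almost everywhere. At such critical points, {\em b)} gives compactness of the blow-ups, and their limits have $Q=0$, which forces them to be one-dimensional. The direction of the limit might depend on the sequence of radii. Its mass does not, so the weak limits of the measures on the left of \eqref{limit} have a density, and Preiss' theorem \cite{Preiss} gives rectifiability. Uniqueness of the direction follows a posteriori.
\end{enumerate}

\subsection{Outline of the paper}
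Section \ref{sec2} contains the algebra of the stress field, the growth lemma described in {\em b)}, and the facts from geometric measure theory that we use. Theorems \ref{Qth} and \ref{Mth} and the two corollaries are proved in Section \ref{sec3}. The example of Theorem \ref{Sth} is constructed in the Appendix.

\medskip
{\em Notations:}
We write $p'=p/(p-1)$. Balls $B_r(x)$ are open, $|A|$ is the Lebesgue measure of $A$ and $\chi_A$ its characteristic function. For a vector field, $(DV)_{ij}=\partial_jV_i$, and matrices carry the Frobenius norm. The seminorm of $C^{0,\beta}(A)$ is $[\,\cdot\,]_{\beta,A}$. A set is countably $(N-1)$-rectifiable if it is covered, up to an $\Hm$-null set, by countably many $C^1$ hypersurfaces. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Preliminaries}\label{sec2}

\subsection{The stress field}
From now on $u$ solves \eqref{equation}. We need the following known regularity results.

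\begin{proposition}\label{reg}
The field $V$ belongs to $C^0(\Omega)\cap W^{1,2}_\loc(\Omega)$. There are $\beta\in(0,1)$ and $C$, depending only on $N$ and $p$, such that for every ball $B_r=B_r(x)\Subset\Omega$
\begin{equation}\label{holder}
\sup_{B_{r/2}}W+r^\beta\,[V]_{\beta,B_{r/2}}\le C\Big(\fint_{B_r}W\,dy+r\,\sup_{B_r}f\Big).
\end{equation}
\end{proposition}

The Sobolev regularity is proved in \cite{CM}, see also \cite{ACF}. Estimate \eqref{holder} is the scale invariant form of the results of \cite{DiB,Tol}, which are usually stated with the $L^{p'}$ average of $W$ on the right. To lower the exponent, let $r=1$. The usual statement and Young's inequality give, for $3/4\le s<t\le1$,
\[
\sup_{B_s}W\le\frac12\,\sup_{B_t}W+\frac{C}{(t-s)^N}\int_{B_1}W\,dy+C\sup_{B_1}f .
\]
By the iteration lemma \cite[Lemma 6.1]{Giusti}, $\sup_{B_{3/4}}W$ is bounded by the right hand side of \eqref{holder}, and \eqref{holder} follows.

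Thus $\Div V=f>0$ almost everywhere. Since $DV=0$ almost everywhere on $Z=\{V=0\}$, we recover $|Z|=0$. Identity \eqref{null} holds for all $X\in W^{1,2}(\Omega;\R^N)$ with compact support: for smooth fields, two integrations by parts give $\int\partial_jV_i\,\partial_iX_j=\int\partial_iV_i\,\partial_jX_j$, and the general case follows by approximation.

Let $\theta=(p-2)/(p-1)$, so that $-\nabla u=W^{-\theta}V$ in $\Omega\setminus Z$. By the chain rule $u\in W^{2,2}_\loc(\Omega\setminus Z)$, and the matrix
\begin{equation}\label{hessian}
-D^2u=W^{-\theta}\,(I-\theta\,\nu\otimes\nu)\,DV
\end{equation}
is symmetric. Note that $1-\theta=1/(p-1)$. Therefore at almost every point, in an orthonormal frame whose last vector is $\nu$, we have
\begin{equation}\label{blocks}
DV=\begin{pmatrix}M&b\\ (p-1)\,b^T&f-\tr M\end{pmatrix},\qquad
D\nu=\frac{(I-\nu\otimes\nu)\,DV}{W}=\frac1W\begin{pmatrix}M&b\\0&0\end{pmatrix},
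\end{equation}
with $b\in\R^{N-1}$ and $M$ symmetric. We define
\[
Q=\tr(DV\,D\nu)=\frac{|M|^2+(p-1)\,|b|^2}{W},\qquad E=DV-f\,\nu\otimes\nu .
\]
This agrees with \eqref{Qgeo}, because $\mathrm{II}=M/W$. For $\eps>0$ we also set
\[
W_\eps=\max\{W,\eps\},\qquad\Phi_\eps=\frac{V}{W_\eps},\qquad q_\eps=\tr(DV\,D\Phi_\eps).
\]
Then $\Phi_\eps\in W^{1,2}_\loc(\Omega)$, $|\Phi_\eps|\le1$, and almost everywhere
\begin{equation}\label{qeps}
q_\eps=\frac{\tr\big((DV)^2\big)}{\eps}\,\chi_{\{W\le\eps\}}+Q\,\chi_{\{W>\eps\}},\qquad
\Div\Phi_\eps=\frac f\eps\,\chi_{\{W\le\eps\}}+\frac{\tr M}{W}\,\chi_{\{W>\eps\}} .
\end{equation}

\begin{lemma}\label{algebra}
There is $C=C(N,p)$ such that, almost everywhere in $\Omega$,
\begin{gather}
W\,|D\nu|+|\tr M|\le C\,|E|,\qquad|E|^2\le C\,W\,Q,\qquad|\nabla W|\le f+|E|,\label{alg1}\\
\frac{|E|^2}{W_\eps}+\frac{f^2+|DV|^2}{\eps}\,\chi_{\{W\le\eps\}}\le C\,q_\eps .\label{alg2}
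\end{gather}
\end{lemma}

\begin{proof}
By \eqref{blocks}, $|E|^2=|M|^2+(1+(p-1)^2)\,|b|^2+(\tr M)^2$ is comparable to $|M|^2+|b|^2$, and hence to $WQ$. Together with $|\nabla W|\le|DV|$, this gives \eqref{alg1}, and also \eqref{alg2} on $\{W>\eps\}$. On $\{W\le\eps\}$ we use
\[
\tr\big((DV)^2\big)=|M|^2+2\,(p-1)\,|b|^2+(f-\tr M)^2\ge c\,|DV|^2
\]
and $f^2+|E|^2\le C\,|DV|^2$.
\end{proof}

\subsection{Growth near a critical point}
The next lemma replaces the Lipschitz continuity of $V$. It makes no use of the continuity of $f$.

\begin{lemma}\label{growth}
Let $x\in Z$, $B_r=B_r(x)\Subset\Omega$, and suppose that $m\le f\le1/m$ in $B_r$ for some $m>0$. Then, with constants depending only on $N$, $p$ and $m$,
\begin{gather}
\sup_{B_{r/2}}W+r^\beta\,[V]_{\beta,B_{r/2}}\le C\,r\,\Big(1+r^{1-N}\int_{B_r\cap\{W>r\}}Q\,dy\Big),\label{up}\\
\int_{B_r}q_r\,dy\ge c\,r^{N-1}.\label{low}
\end{gather}
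\end{lemma}

\begin{proof}
The function $r^{-p'}u(x+ry)$ solves \eqref{equation} with source $f(x+ry)$. Its stress field is $V(x+ry)/r$, and the corresponding quantities $Q$ and $q_1$ are $r\,Q(x+ry)$ and $r\,q_r(x+ry)$. We may therefore assume that $x=0$ and $r=1$. Let
\[
A=1+\int_{B_1\cap\{W>1\}}Q\,dy,\qquad g=\sqrt{\max\{W,1\}},\qquad\bar g=\fint_{B_1}g\,dy .
\]
By \eqref{alg1},
\[
|\nabla g|^2=\frac{|\nabla W|^2}{4\,W}\,\chi_{\{W>1\}}\le C\,(1+Q)\,\chi_{\{W>1\}},
\]
so Poincar\'e's inequality gives
\begin{equation}\label{poinc}
\int_{B_1}|g-\bar g|^2\,dy\le C\,A .
\end{equation}
Since $W\le g^2$, we deduce from \eqref{holder} and \eqref{poinc} that
\begin{equation}\label{up0}
\sup_{B_{1/2}}W+[V]_{\beta,B_{1/2}}\le C\,(A+\bar g^2).
\end{equation}
To obtain \eqref{up} it remains to show that $\bar g^2\le CA$, and we may suppose that $\bar g^2\ge4A\ge4$. As $V(0)=0$, \eqref{up0} then yields $W(y)\le C\,\bar g^2|y|^\beta$ in $B_{1/2}$. Hence $g\le\bar g/2$ in a ball $B_\rho$ with $\rho=\rho(N,p,m)>0$, and \eqref{poinc} gives $|B_\rho|\,\bar g^2/4\le CA$, as required.

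In proving \eqref{low} we may assume that $\int_{B_1}q_1\le1$. Then $A\le2$ by \eqref{qeps}. By \eqref{up} and $V(0)=0$, we have $W\le1$ in a ball whose radius depends only on $N$, $p$ and $m$. In that ball $q_1\ge c\,m^2$ by \eqref{alg2}.
\end{proof}

\subsection{Densities of measures}
Let $\kappa_N$ be the volume of the unit ball of $\R^{N-1}$. The density of a Radon measure $\sigma$ at $x$ is
\[
\Theta(\sigma,x)=\lim_{r\downarrow0}\frac{\sigma(B_r(x))}{\kappa_N\,r^{N-1}},
\]
when the limit exists. We denote by $\sigma_{x,r}$ the rescaled measure $A\mapsto r^{1-N}\sigma(x+rA)$.

\begin{proposition}\label{gmt}
Let $\sigma$ be a finite Radon measure on $\R^N$ and let $0\le h\in L^1(\R^N)$.
\begin{enumerate}
\item $\int_{B_r(x)}h=o(r^{N-1})$ as $r\downarrow0$, for $\Hm$-almost every $x$.
\item If $\sigma$ is concentrated on a Lebesgue null set, then $\int_{B_r(x)}h=o\big(\sigma(B_r(x))\big)$ as $r\downarrow0$, for $\sigma$-almost every $x$.
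\item If $\Theta(\sigma,\cdot)\ge t$ on a Borel set $A$, then $\sigma(A)\ge t\,\Hm(A)$.
\item If $\Theta(\sigma,x)$ exists and is positive and finite for $\sigma$-almost every $x$, then $\sigma=\Theta(\sigma,\cdot)\,\Hm\res S$ for a countably $(N-1)$-rectifiable Borel set $S$. Moreover, for $\sigma$-almost every $x$ the measures $\sigma_{x,r}$ converge weakly, as $r\downarrow0$, to $\Theta(\sigma,x)\,\Hm\res\pi_x$, where $\pi_x$ is the approximate tangent plane of $S$ at $x$.
\end{enumerate}
\end{proposition}

For (1) see \cite[Section 2.4.3]{EG}. Statements (2) and (3) are contained in \cite[Theorems 2.22 and 2.56]{AFP}. Statement (4) is Preiss' theorem \cite{Preiss}, combined with \cite[Theorem 2.83]{AFP}.

\section{Proof of the main theorems and their consequences}\label{sec3}

On a compact set disjoint from $Z$ the function $W$ is bounded from below, so it is enough to work near a point $x_0\in Z$. Choose $R_0\in(0,1)$ such that $B_{2R_0}(x_0)\Subset\Omega$, and let $m\le f\le1/m$ and $f$ have modulus $\omega$ in this ball. With a standard mollifier $\varrho\ge 0$ supported in the unit ball, define
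\[
F(x,t)=\int f(x-ty)\,\varrho(y)\,dy,\qquad x\in B_{R_0}(x_0),\quad0<t<R_0 .
\]
Then $F$ is smooth and
\begin{equation}\label{F}
m\le F\le\frac1m,\qquad|F(x,t)-f(x)|\le\omega(t),\qquad|\nabla_xF|+|\partial_tF|\le C\,\frac{\omega(t)}{t}.
\end{equation}
The last bound holds because the first derivatives of the kernel $t^{-N}\varrho(\cdot/t)$, in space and in $t$, have zero mean and $L^1$ norm at most $C/t$.

Let $t_0\in(0,R_0)$, to be fixed in Lemma \ref{energy}. Since $W(x_0)=0$, there is $R\in(0,R_0)$ such that $W\le t_0$ in $B:=B_R(x_0)$. We set $B'=B_{R/2}(x_0)$ and, for $0<\eps\le t_0$,
\[
G_\eps(x)=\frac{1}{F(x,W_\eps(x))},\qquad x\in B .
\]

\begin{lemma}\label{key}
There is $C=C(N,p,m)$ such that, for all $\zeta\in C^1_c(B)$ and $0<\eps\le t_0$,
\begin{equation}\label{keyineq}
\Big|\int\zeta\,G_\eps\,q_\eps+\int\Phi_\eps\cdot\nabla\zeta\,\Big|\le C\int|\nabla\zeta|\,|E|+C\int|\zeta|\,\frac{\omega(W_\eps)}{W_\eps}\,\big(\chi_{\{W\le\eps\}}+|E|+|E|^2\big).
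\end{equation}
\end{lemma}

\begin{proof}
Both $G_\eps$ and $\Phi_\eps$ are bounded and belong to $W^{1,2}(B)$, so we can take $X=\zeta\,G_\eps\,\Phi_\eps$ in \eqref{null}. This gives
\[
\int\zeta\,G_\eps\,q_\eps+\int(DV\,\Phi_\eps)\cdot\nabla(\zeta G_\eps)=\int\zeta\,f\,G_\eps\,\Div\Phi_\eps+\int f\,\Phi_\eps\cdot\nabla(\zeta G_\eps).
\]
Since $\Phi_\eps$ is parallel to $\nu$, we have $DV\,\Phi_\eps-f\,\Phi_\eps=E\,\Phi_\eps$. Using also $\int\zeta\Div\Phi_\eps=-\int\Phi_\eps\cdot\nabla\zeta$, we obtain
\begin{equation}\label{keyid}
\int\zeta\,G_\eps\,q_\eps+\int\Phi_\eps\cdot\nabla\zeta=\int\zeta\,(f\,G_\eps-1)\,\Div\Phi_\eps-\int(E\,\Phi_\eps)\cdot\nabla(\zeta G_\eps).
\end{equation}
By \eqref{F}, \eqref{qeps} and \eqref{alg1},
\begin{equation}\label{Gbounds}
|f\,G_\eps-1|\le C\,\omega(W_\eps),\qquad|\Div\Phi_\eps|\le C\,\frac{\chi_{\{W\le\eps\}}+|E|}{W_\eps},\qquad|\nabla G_\eps|\le C\,\frac{\omega(W_\eps)}{W_\eps}\,(1+|E|).
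\end{equation}
Inserting these bounds in \eqref{keyid} proves the claim.
\end{proof}

\begin{lemma}\label{energy}
If $t_0$ is small enough, there is $C$ independent of $\eps\in(0,t_0]$ such that
\begin{equation}\label{en}
\int_{B'}\Big(q_\eps+\frac{\omega(W_\eps)^2}{W_\eps}\Big)\,dx\le C\exp\Big(C\int_\eps^1\frac{\omega(s)^2}{s}\,ds\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta\in(0,1]$ and suppose that $\omega(t_0)\le\delta$, so that $\omega(W_\eps)\le\delta$ in $B$. We apply \eqref{keyineq} to $\zeta=\eta^2$, where $\eta\in C^1_c(B)$, $0\le\eta\le1$ and $\eta=1$ on $B'$. By \eqref{alg2}, the bound $f\ge m$ and Young's inequality,
\begin{align*}
\frac{\omega(W_\eps)}{W_\eps}\,\big(\chi_{\{W\le\eps\}}+|E|^2\big)&\le C\,\delta\,q_\eps,\\
\frac{\omega(W_\eps)}{W_\eps}\,|E|&\le C\,\delta\,q_\eps+\frac1\delta\,\frac{\omega(W_\eps)^2}{W_\eps},\\
\eta\,|\nabla\eta|\,|E|&\le C\,\delta\,\eta^2q_\eps+\frac1\delta\,|\nabla\eta|^2\,W_\eps .
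\end{align*}
Since $G_\eps\ge m$ and $W_\eps\le1$, it follows that
\[
m\int\eta^2q_\eps\le C_1\,\delta\int\eta^2q_\eps+\frac{C_1}{\delta}\int\Big(\eta\,|\nabla\eta|+|\nabla\eta|^2+\eta^2\,\frac{\omega(W_\eps)^2}{W_\eps}\Big),
\]
where $C_1$ depends only on $N$, $p$ and $m$. We now fix $\delta=\min\{1,m/(2C_1)\}$, and then $t_0$, $R$ and $\eta$. The integral on the left is finite because $V\in W^{1,2}(B)$, so
\begin{equation}\label{en1}
\int\eta^2q_\eps\le C+C\int\eta^2\,\frac{\omega(W_\eps)^2}{W_\eps}.
\end{equation}

Set $a(s)=s^{-1}\int_{\{W\le s\}}\eta^2\,dx$ for $s>0$. Since $\omega$ is non-decreasing, $\omega(t)^2/t\le2\int_t^{2t}\omega(s)^2s^{-2}\,ds$ for all $t>0$. Taking $t=W_\eps(x)\in[\eps,t_0]$ and using Fubini's theorem, we get
\begin{equation}\label{en2}
\int\eta^2\,\frac{\omega(W_\eps)^2}{W_\eps}\le2\int_\eps^{2t_0}\frac{\omega(s)^2}{s}\,a(s)\,ds\le C\,J(\eps),\qquad J(\eps):=1+\int_\eps^{t_0}\frac{\omega(s)^2}{s}\,a(s)\,ds .
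\end{equation}
On the other hand, $a(\eps)\le C\int\eta^2q_\eps$ by \eqref{alg2}. Thus \eqref{en1} and \eqref{en2} give $a\le CJ$ on $(0,t_0]$. The function $J$ is locally Lipschitz, $J(t_0)=1$, and
\[
-J'(\eps)\le C\,\frac{\omega(\eps)^2}{\eps}\,J(\eps)\qquad\text{for almost every }\eps\in(0,t_0).
\]
Hence $J(\eps)\le\exp\big(C\int_\eps^{t_0}\omega(s)^2s^{-1}ds\big)$, and \eqref{en} follows from \eqref{en1} and \eqref{en2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Qth}]
Denote by $\Lambda(\eps)$ the right hand side of \eqref{en}, and let $0<\eps\le\min\{t_0,R/4\}$. By \eqref{alg2},
\begin{equation}\label{sub}
\int_{B'\cap\{W\le\eps\}}\big(1+|DV|^2\big)\,dx\le C\,\eps\,\Lambda(\eps).
\end{equation}
Let $x_1,\dots,x_k$ be a maximal family of points of $Z\cap B_{R/4}(x_0)$ with mutual distances at least $2\eps$. The balls $B_\eps(x_i)$ are disjoint and contained in $B'$, so \eqref{low} and \eqref{en} give $c\,k\,\eps^{N-1}\le\Lambda(\eps)$. By maximality, the balls $B_{3\eps}(x_i)$ cover the $\eps$-neighbourhood of $Z\cap B_{R/4}(x_0)$. This neighbourhood therefore has measure at most $C\,\eps\,\Lambda(\eps)$.

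Now cover $Z\cap K$ with finitely many such balls $B_{R/4}(x_0)$. On the rest of $K$ the function $W$ has a positive lower bound. This proves \eqref{quant} for small $\eps$, and hence for all $\eps<1$ after increasing $C$.

Finally, a continuous function has a modulus on every compact set. Since $\omega(s)\to0$ as $s\downarrow0$, for each $\gamma>0$ we have
\begin{equation}\label{subpoly}
\exp\Big(C\int_\eps^1\frac{\omega(s)^2}{s}\,ds\Big)\le C_\gamma\,\eps^{-\gamma}\qquad\text{for }0<\eps<1,
\end{equation}
which gives the bound on the dimension.
\end{proof}

We turn to the blow-up analysis. For $x\in Z$ and $r>0$ let $V_r(y)=V(x+ry)/r$.

\begin{lemma}\label{blowup}
Let $x\in Z$ be such that $\int_{B_r(x)}Q=o(r^{N-1})$ as $r\downarrow0$. Then $E(x+r\,\cdot)\to0$ in $L^2_\loc(\R^N)$. Moreover, every sequence $r_j\downarrow0$ has a subsequence along which, for some unit vector $e$,
\begin{equation}\label{linear}
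V_{r_j}(y)\to f(x)\,(y\cdot e)\,e\qquad\text{locally uniformly in }\R^N .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\rho>0$. Applying \eqref{up} in $B_{2\rho r}(x)$, we see that $V_r$ is bounded in $C^{0,\beta}(B_\rho)$ as $r\downarrow0$. In particular $W\le C_\rho\,r$ in $B_{\rho r}(x)$, and \eqref{alg1} gives
\[
\int_{B_\rho}|E(x+ry)|^2\,dy\le C\,r^{-N}\int_{B_{\rho r}(x)}W\,Q\le C_\rho\,r^{1-N}\int_{B_{\rho r}(x)}Q\to0 .
\]
Let $\nu_r=V_r/|V_r|$. We have
\begin{equation}\label{DVr}
DV_r=f(x+r\,\cdot)\,\nu_r\otimes\nu_r+E(x+r\,\cdot),\qquad|V_r|\,|D\nu_r|\le C\,|E(x+r\,\cdot)| .
\end{equation}
Along a subsequence, $V_{r_j}$ converges locally uniformly, and weakly in $W^{1,2}_\loc(\R^N)$, to a field $V_*$ with $V_*(0)=0$ and $\Div V_*=f(x)>0$. As $DV_*=0$ almost everywhere on $\{V_*=0\}$, the open set $\{V_*\ne0\}$ has full measure.

Let $U$ be one of its connected components. In $U$ the fields $\nu_{r_j}$ converge locally uniformly to $V_*/|V_*|$, and $D\nu_{r_j}\to0$ in $L^2_\loc(U)$ by \eqref{DVr}. Hence $V_*/|V_*|$ is a constant unit vector $e$ in $U$, and \eqref{DVr} gives $DV_*=f(x)\,e\otimes e$ there. It follows that, for some $s\in\R$,
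\[
V_*(y)=f(x)\,(y\cdot e-s)\,e\quad\text{in }U,\qquad U\subseteq\{y\cdot e>s\}.
\]
Since $V_*$ is continuous and vanishes on $\partial U$, we have $\partial U\subseteq\{y\cdot e=s\}$. So $U$ is open and closed in the half-space $\{y\cdot e>s\}$, and coincides with it.

The components of $\{V_*\ne0\}$ are thus disjoint open half-spaces covering almost all of $\R^N$. There must be exactly two of them, with a common boundary, and this boundary contains the origin because $V_*(0)=0$. This is \eqref{linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mth}]
The volume bound follows from Theorem \ref{Qth} and \eqref{dini}, and it implies that $\Hm(Z\cap K)<\infty$. The other statements are local, so we prove them in the ball $B'$, with $\omega$ satisfying \eqref{dini}. The right hand side of \eqref{en} is now bounded. Letting $\eps\downarrow0$, by Fatou's lemma and $|Z|=0$ we obtain
\begin{equation}\label{h}
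h:=Q+\frac{\omega(W)^2}{W}\in L^1(B').
\end{equation}
By \eqref{sub}, the measures $\eps^{-1}f\,\chi_{\{W\le\eps\}}\,dx$ have bounded mass in $B'$. Let $\sigma$ be their weak limit in $B'$ along any sequence $\eps_j\downarrow0$ for which it exists. It is a finite measure concentrated on $Z\cap B'$. We extend $\sigma$ and $h$ by zero outside $B'$, and we shall prove that $\sigma=2\,\Hm\res(Z\cap B')$.

\medskip
{\em Step 1: the limit of \eqref{keyineq}.}
We claim that
\begin{equation}\label{sigma}
\Big|\int\zeta\,d\sigma+\int\nu\cdot\nabla\zeta\,dx\Big|\le C\int\big(|\zeta|\,h+|\nabla\zeta|\,|E|\big)\,dx\qquad\text{for all }\zeta\in C^1_c(B').
\end{equation}
By \eqref{alg1}, \eqref{h} and $|Z|=0$,
\[
\frac1\eps\int_{B'\cap\{W\le\eps\}}|E|^2\le C\int_{B'\cap\{W\le\eps\}}Q\to0\qquad\text{as }\eps\downarrow0 .
\]
Since $|B'\cap\{W\le\eps\}|\le C\eps$, the Cauchy--Schwarz inequality then gives
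\begin{equation}\label{small}
\frac1\eps\int_{B'\cap\{W\le\eps\}}\big(\omega(\eps)+|E|+|E|^2\big)\to0 .
\end{equation}
From $DV=f\,\nu\otimes\nu+E$ we get $|\tr((DV)^2)-f^2|\le C\,(|E|+|E|^2)$. Together with \eqref{qeps}, \eqref{small} and the first bound in \eqref{Gbounds}, this implies
\begin{equation}\label{small2}
\int_{B'\cap\{W\le\eps\}}\Big|G_\eps\,q_\eps-\frac f\eps\Big|\to0 .
\end{equation}
By \eqref{small}, the contribution of $\{W\le\eps\}$ to the last integral in \eqref{keyineq} tends to zero as well. On $\{W>\eps\}$ we have $0\le G_\eps\,q_\eps\le Q/m$ and, by \eqref{alg1},
\[
\frac{\omega(W)}{W}\,\big(|E|+|E|^2\big)\le C\,\Big(\frac{\omega(W)}{\sqrt W}\,\sqrt Q+Q\Big)\le C\,h .
\]
Finally, $\Phi_\eps\to\nu$ boundedly and almost everywhere. Letting $\eps=\eps_j\downarrow0$ in \eqref{keyineq} proves \eqref{sigma}.

\medskip
{\em Step 2: the good points.}
Consider the Borel set
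\[
Z_0=\Big\{x\in Z\cap B':\int_{B_r(x)}h=o(r^{N-1})\ \text{ as }r\downarrow0\Big\}.
\]
By Proposition \ref{gmt}\,(1), $\Hm\big((Z\cap B')\setminus Z_0\big)=0$. We claim that $\sigma$ is also concentrated on $Z_0$.

Let $x\in Z$ and $B_r=B_r(x)\subset B'$. In \eqref{sigma} take $\zeta$ supported in $B_{r/2}$, with $0\le\zeta\le1$, $\zeta=1$ on $B_{r/4}$ and $|\nabla\zeta|\le C/r$. Since $|E|/r\le C\,(Q+W/r^2)$ by \eqref{alg1}, estimate \eqref{up} yields
\begin{equation}\label{iter}
\sigma(B_{r/4})\le C\,r^{N-1}+C\int_{B_r}h+C\,r^{N-2}\sup_{B_{r/2}}W\le C\,r^{N-1}+C\int_{B_r}h .
\end{equation}
By Proposition \ref{gmt}\,(2), for $\sigma$-almost every $x$ we have $\int_{B_r}h=o(\sigma(B_r))$. For such a point, set $\psi(r)=r^{1-N}\sigma(B_r)$. Then \eqref{iter} gives $r_0>0$ such that
\[
\psi(r/4)\le C+\tfrac12\,\psi(r)\qquad\text{for }0<r\le r_0 .
\]
As $\psi$ is bounded on $[r_0/4,r_0]$, iteration shows that it is bounded on $(0,r_0]$. Therefore $\int_{B_r}h=o(r^{N-1})$, that is, $x\in Z_0$.

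\medskip
{\em Step 3: the density of $\sigma$.}
Let $x\in Z_0$, so that Lemma \ref{blowup} applies, and let $r_j\downarrow0$ be a sequence along which \eqref{linear} holds. Given $\zeta\in C^1_c(B_\rho)$, we apply \eqref{sigma} to $\zeta((\cdot-x)/r)$ with $r$ small, and divide by $r^{N-1}$. We find
\[
\Big|\int\zeta\,d\sigma_{x,r}+\int\nu_r\cdot\nabla\zeta\,dy\Big|\le C_\zeta\,\Big(r^{1-N}\int_{B_{\rho r}(x)}h+\int_{B_\rho}|E(x+ry)|\,dy\Big),
\]
and the right hand side tends to zero with $r$. By \eqref{linear}, $\nu_{r_j}(y)\to\operatorname{sign}(y\cdot e)\,e$ almost everywhere, so
\[
\lim_{j\to\infty}\int\zeta\,d\sigma_{x,r_j}=-\int\operatorname{sign}(y\cdot e)\,\partial_e\zeta\,dy=2\int_{e^\perp}\zeta\,d\Hm .
\]
The measures being non-negative, this means that
\begin{equation}\label{tangent}
\sigma_{x,r_j}\rightharpoonup2\,\Hm\res e^\perp .
\end{equation}
The limit does not charge $\partial B_1$, hence $r_j^{1-N}\sigma(B_{r_j}(x))\to2\,\kappa_N$. This value does not depend on $e$, and every sequence of radii tending to zero has a subsequence satisfying \eqref{linear}. We conclude that $\Theta(\sigma,x)=2$ for all $x\in Z_0$.

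\medskip
{\em Step 4: conclusion.}
By Steps 2 and 3 and Proposition \ref{gmt}\,(4), $\sigma=2\,\Hm\res S$ for a countably $(N-1)$-rectifiable Borel set $S\subseteq Z_0$. By Proposition \ref{gmt}\,(3), $2\,\Hm(Z_0\setminus S)\le\sigma(Z_0\setminus S)=0$. Hence $Z\cap B'$ coincides with $S$ up to an $\Hm$-null set, which completes the proof of (1).

It also follows that $\sigma=2\,\Hm\res(Z\cap B')$. Since the limit does not depend on the sequence $\eps_j$, we obtain (2).

At $\Hm$-almost every $x\in Z_0$ the whole family $\sigma_{x,r}$ converges to $2\,\Hm\res\pi_x$. By \eqref{tangent}, every vector $e$ occurring in \eqref{linear} is then normal to $\pi_x$. The limit in \eqref{linear} is therefore the same for all sequences, and $V_r(y)\to f(x)\,(y\cdot e)\,e$ locally uniformly as $r\downarrow0$. This is the differentiability claimed in (3). The expansion of $u$ follows by integrating $\nabla u=-|V|^{p'-2}V$ along segments issuing from $x$.
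\end{proof}

We now prove the two corollaries.

\begin{proof}[Proof of Corollary \ref{summ}]
Let $K\subset\Omega$ be compact and $0<s<1$. We sum over the sets $\{2^{-k-1}<W\le2^{-k}\}$, using \eqref{quant} and \eqref{subpoly} with $\gamma<1-s$. Since $|Z|=0$, we get
\begin{equation}\label{weighted}
\int_KW^{-s}\,\big(1+|DV|^2\big)\,dx<\infty .
\end{equation}
This contains the first assertion.

Recall that $\theta=(p-2)/(p-1)<1$. The fields $W_\eps^{-\theta}V$ belong to $W^{1,2}_\loc(\Omega)$, converge locally uniformly to $-\nabla u$, and satisfy
\[
|D(W_\eps^{-\theta}V)|\le C\,W_\eps^{-\theta}\,|DV| .
\]
If $p\le2$, then $\theta\le0$ and the right hand side is bounded in $L^2_\loc$. The same holds for $2<p<3$ by \eqref{weighted}, because $0<2\theta<1$. If $p\ge3$ and $1<s<1/\theta$, then $s<2$ and
\[
W_\eps^{-s\theta}\,|DV|^s\le W^{-s\theta}\,(1+|DV|^2),
\]
which is locally summable by \eqref{weighted}. Weak compactness gives (1).

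Suppose now that $f$ is locally square-Dini. Then \eqref{quant} gives $|K\cap\{W\le\eps\}|\le C\eps$, which says that $1/W$ is in weak $L^1(K)$. If $p>3$, then $2\theta>1$, and a dyadic summation of \eqref{quant} yields
\[
\int_{K\cap\{W>\eps\}}W^{-2\theta}\,|DV|^2\,dx\le C\,\eps^{1-2\theta}\qquad\text{for }0<\eps<1 .
\]
By \eqref{hessian} and Chebyshev's inequality, $|K\cap\{|D^2u|>t\}|\le C\eps+C\,t^{-2}\eps^{1-2\theta}$. For $t>1$, the choice $\eps=t^{-1/\theta}$ gives the required bound $C\,t^{-1/\theta}$.

Finally, if $1/W\in L^1_\loc(\Omega)$, then $\eps^{-1}|K\cap\{W\le\eps\}|\le\int_{K\cap\{W\le\eps\}}W^{-1}\to0$ for every $K$, and \eqref{limit} forces $\Hm(Z)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
We have $u\in C^{1,\alpha'}(\overline\Omega)$ for some $\alpha'>0$ by \cite{Lieb}, while $u>0$ in $\Omega$ and $\nabla u\ne0$ on $\partial\Omega$ by \cite{Vaz}. Thus $Z$ is compact, and by Schauder theory $u$ is of class $C^2$ up to the boundary in a neighbourhood of $\partial\Omega$. Together with \eqref{h}, this gives $Q\in L^1(\Omega)$.

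Let $\zeta$ be Lipschitz with compact support in $\Omega$. Since $f\equiv1$, identity \eqref{null} with $X=\zeta\,\Phi_\eps$ reads
\[
\int\zeta\,q_\eps=-\int(DV\,\Phi_\eps)\cdot\nabla\zeta .
\]
We let $\eps\downarrow0$, using \eqref{qeps}, \eqref{limit} and \eqref{small2}, in which now $G_\eps\equiv1$. This gives
\begin{equation}\label{bochner}
2\int_Z\zeta\,d\Hm+\int_\Omega\zeta\,Q\,dx=-\int_\Omega(DV\,\nu)\cdot\nabla\zeta\,dx .
\end{equation}
Take $\zeta=\min\{1,(u-t)_+/t\}$ with $t>0$ small. Then $-\nabla\zeta=t^{-1}|\nabla u|\,\nu$ on $\{t<u<2t\}$, and $\nabla\zeta=0$ almost everywhere else. By \eqref{blocks}, $(DV\,\nu)\cdot\nu=1-W\Div\nu$. By the coarea formula, the right hand side of \eqref{bochner} equals
\[
\frac1t\int_t^{2t}\int_{\{u=s\}}(1-W\Div\nu)\,d\Hm\,ds .
\]
Since $\Div\nu=H$ on $\partial\Omega$, the formula follows as $t\downarrow0$.
\end{proof}

\appendix

\section{A critical set of infinite measure}

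Here we prove Theorem \ref{Sth}. The critical set will be the graph of a Weierstrass function, and the solution will be a power of a regularised distance from it. For free boundaries which are flat at small scales but not smooth, in the obstacle problem with continuous non-Dini data, see \cite{Blank}.

Let $\omega$ be a modulus for which \eqref{dini} fails. Replacing it by $\min\{\omega,\omega(1)\}$, we may assume that it is bounded. We repeatedly use that $\omega(s)/s$ is non-increasing, by concavity.

Set $\omega_k=\omega(2^{-k})$, $a_0=\omega_0$ and $a_k=\omega_k-\omega_{k-1}/2$ for $k\ge1$. Then
\begin{equation}\label{ak}
0\le a_k\le\omega_k,\qquad\sum_{j=0}^ka_j\,2^{j-k}=\omega_k .
\end{equation}
The failure of \eqref{dini} means that $\sum_k\omega_k^2=\infty$. By \eqref{ak} and Young's convolution inequality, $\sum_ka_k^2=\infty$ as well. For a small $\delta>0$, define
\[
g(t)=\delta\sum_{k\ge0}a_k\,2^{-k}\cos(2^kt),\qquad\Sigma=\{x\in\R^N:x_2=g(x_1)\},\qquad d=\dist(\cdot,\Sigma).
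\]

\begin{lemma}\label{graph}
We have $\Hm(\Sigma\cap B)=\infty$ for every ball $B$ centred on $\Sigma$. Moreover, for all $z\in\Sigma$ and $r>0$ there is a hyperplane $\pi$ such that
\begin{equation}\label{flat}
|d-\dist(\cdot,\pi)|\le36\,\delta\,\omega(r)\,r\qquad\text{in }B_r(z).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $g$ has bounded variation on $[0,2\pi]$. Then the Fej\'er means of the lacunary series $\sum a_k\sin(2^kt)$ are bounded in $L^1$. The $L^1$ and $L^2$ norms are equivalent on lacunary polynomials \cite[Chapter V, \S8]{Zyg}, so $\sum a_k^2<\infty$, a contradiction. For every $k$, the function $g$ is the sum of a smooth function and of one with period $2^{1-k}\pi$. It therefore has infinite variation on every interval. Each arc of its graph has infinite length, and the first claim follows by slicing.

For the second claim, we show that for all $t_*\in\R$ and $s>0$ there is an affine function $L$ with
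\begin{equation}\label{zyg}
L(t_*)=g(t_*),\qquad|g-L|\le9\,\delta\,\omega(s)\,s\quad\text{on }[t_*-s,t_*+s].
\end{equation}
If $s>1$, a constant will do, since $|g|\le2\,\delta\,\omega(1)$. If $2^{-k-1}<s\le2^{-k}$ with $k\ge0$, let the slope of $L$ be the derivative at $t_*$ of the partial sum of $g$ up to the index $k$. By Taylor's formula and \eqref{ak},
\[
|g-L|\le\frac{\delta\,s^2}{2}\sum_{j\le k}a_j\,2^j+2\,\delta\sum_{j>k}a_j\,2^{-j}\le\delta\,\omega_k\,\Big(\frac{s^2\,2^k}{2}+2^{1-k}\Big)\le\frac92\,\delta\,\omega_k\,s ,
\]
and $\omega_k\le2\,\omega(s)$. This proves \eqref{zyg}.

Now take $t_*=z_1$, $s=2r$ and $\pi=\{x_2=L(x_1)\}$. Both $\Sigma$ and $\pi$ contain $z$, so their nearest points to any $y\in B_r(z)$ lie in $B_{2r}(z)$. Moving these points in the $x_2$ direction and using \eqref{zyg}, we obtain \eqref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sth}]
In this proof $C$ depends only on $N$ and $p$, and we write $\tau=\delta\,\omega$. Given $x\notin\Sigma$, apply \eqref{flat} with $r=2\,d(x)$ at a point $z\in\Sigma$ nearest to $x$. If $\delta$ is small, the hyperplane $\pi$ does not meet $B_{d(x)/2}(x)$. In this ball $\dist(\cdot,\pi)$ thus coincides with an affine function $\ell_x$, and
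\begin{equation}\label{ell}
|\nabla\ell_x|=1,\qquad|d-\ell_x|\le C\,\tau(d(x))\,d(x)\quad\text{in }B_{d(x)/2}(x).
\end{equation}

Let $\{\varphi_j\}$ be a Whitney partition of unity of $\R^N\setminus\Sigma$, see \cite[Chapter VI]{Stein}. We choose it so that $\varphi_j$ is supported in $B_{d_j/4}(x_j)$, where $d_j=d(x_j)$, the supports have bounded overlap, and $|D^k\varphi_j|\le C\,d_j^{-k}$ for $k\le3$. Define
\[
\rho=\sum_j\varphi_j\,\ell_{x_j}\quad\text{in }\R^N\setminus\Sigma,\qquad\rho=0\quad\text{on }\Sigma .
\]
If $x$ lies in the support of $\varphi_j$, then $\frac34d_j\le d(x)\le\frac54d_j$, and $B_{d_j/4}(x)$ is contained in both $B_{d_j/2}(x_j)$ and $B_{d(x)/2}(x)$. By \eqref{ell}, the affine function $\ell_{x_j}-\ell_x$ is bounded by $C\,\tau(d(x))\,d(x)$ on $B_{d_j/4}(x)$, so its gradient is bounded by $C\,\tau(d(x))$. Differentiating $\rho-\ell_x=\sum_j\varphi_j\,(\ell_{x_j}-\ell_x)$ at the point $x$, we find that in $\R^N\setminus\Sigma$
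\begin{equation}\label{rho}
\frac{|\rho-d|}{d}+\big||\nabla\rho|-1\big|+d\,|D^2\rho|+d^2\,|D^3\rho|\le C\,\tau(d).
\end{equation}
We take $\delta$ so small that the right hand side is at most $1/2$.

Set $u=-\rho^{p'}/p'$. By \eqref{rho}, $u\in C^1(\R^N)$ and its critical set is exactly $\Sigma$. Its stress field is continuous, vanishes on $\Sigma$, and equals $\rho\,|\nabla\rho|^{p-2}\nabla\rho$ outside $\Sigma$, where it has bounded derivatives. It is therefore Lipschitz in $\R^N$. Since $|\Sigma|=0$, we have $-\Delta_pu=f$ weakly in $\R^N$, with
\[
f=|\nabla\rho|^p+\rho\,\Delta_p\rho\quad\text{in }\R^N\setminus\Sigma,\qquad f=1\quad\text{on }\Sigma .
\]
By \eqref{rho}, $|f-1|+d\,|\nabla f|\le C\,\tau(d)$ outside $\Sigma$.

It remains to estimate the modulus of $f$. Let $x\ne y$ and $s=|x-y|$. If $s\le d(x)/2$, then
\[
|f(x)-f(y)|\le C\,s\,\frac{\tau(d(x))}{d(x)}\le C\,\tau(s).
\]
Otherwise $d(x)$ and $d(y)$ are at most $3s$, and $|f(x)-f(y)|\le|f(x)-1|+|f(y)-1|\le C\,\tau(s)$ again. For small $\delta$, the function $f$ thus has modulus $\omega$ and takes values in $[1/2,2]$. The statement on $Z=\Sigma$ is the first part of Lemma \ref{graph}.
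\end{proof}

\end{document}
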